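\documentclass{article}
\usepackage[left=3.5cm,right=3.5cm,top=3.2cm,bottom=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}[1]
 {\begin{proof}[Proof of Claim~#1]\renewcommand{\qedsymbol}{$\boxdot$}}
 {\end{proof}}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}

\title{A short proof of the Ryser-Brualdi-Stein conjecture\\ for large even $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A transversal of a Latin square is a set of cells no two of which agree in their row, column or symbol. Montgomery proved in 2023 that, once $n$ is large enough, all Latin squares of order $n$ have transversals with $n-1$ cells, which settles the Ryser-Brualdi-Stein conjecture for large even $n$. We give a short proof of this theorem. A random greedy transversal is enlarged one cell at a time by exchanges of logarithmic size, which are found by a second moment calculation. The proof uses no absorbers, expanders or structural analysis of the square, and the only result it quotes is Azuma's inequality.
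\end{abstract}

\section{Introduction}\label{sec:intro}

Questions about transversals are as old as Euler's work on orthogonal Latin squares. An $n\times n$ array is a \emph{Latin square of order $n$} if its rows and columns are all permutations of the same $n$ symbols. A set of its cells is a \emph{transversal} if no two of them agree in their row, column or symbol, and a transversal is \emph{full} if it has $n$ cells. When $n$ is even, the addition table of $\mathbb{Z}_n$ has no full transversal. The following conjecture, which combines conjectures of Ryser~\cite{Ryser}, Brualdi (see~\cite{BR}) and Stein~\cite{Stein}, says that nothing worse can happen. Its history is described in the survey~\cite{survey}.

\begin{conjecture}[Ryser-Brualdi-Stein]\label{conj:RBS}
The largest transversal in a Latin square of order $n$ has at least $n-1$ cells, and has $n$ cells when $n$ is odd.
\end{conjecture}

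A lower bound of $n-\sqrt n$ was found in 1978 by Brouwer, de Vries and Wieringa~\cite{BVW} and by Woolbright~\cite{Wool}. It was raised to $n-O(\log^2n)$ by Shor~\cite{Shor} and Hatami and Shor~\cite{HS}, and to $n-O(\log n/\log\log n)$ by Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY}. Montgomery~\cite{Mont} then reached $n-1$ for all large $n$.

\begin{theorem}[Montgomery]\label{thm:main}
For all sufficiently large $n$, each Latin square of order $n$ has a transversal with $n-1$ cells.
\end{theorem}

The proof in~\cite{Mont} is long. It uses sublinear expanders to extract an approximate algebraic structure from an arbitrary Latin square, builds absorbers adapted to this structure, and combines them with an `addition structure' and the semi-random method. We know of no other proof. In particular, the recent solution of Andersen's conjecture for large $n$ by Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP} takes the results of~\cite{Mont} as an input.

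Here we give a short, self-contained proof of Theorem~\ref{thm:main} which treats all Latin squares alike. Its overall plan is that of Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY}: take a random transversal, extend it to an almost-full one with R\"odl's nibble~\cite{Rodl}, and then gain one cell at a time by small exchanges. The exchanges in~\cite{KPSY} follow alternating paths which spend an unused symbol at each step, so they stop when there are too few unused symbols to fill a path. Our contribution is a family of exchanges which need only two unused rows, columns and symbols, together with a proof that a \emph{dense} random transversal admits many of them.

Several other ideas are borrowed. Reusing the symbols released earlier in an exchange goes back to~\cite{BVW,Shor,Wool}. The spare row, column and symbol in our exchanges serve the same purpose as the `remainder vertices' of~\cite{Mont}. To get a very small failure probability from a second moment estimate, we apply Azuma's inequality to the size of a largest disjoint family, a device due to Bollob\'as~\cite{Boll} which we use as in~\cite[Chapter~7]{AS}. Finally, the random greedy process is well understood (see, for example,~\cite{BB,Spencer}), and our analysis of it is routine.

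Section~\ref{sec:expo} sets up the problem and sketches the argument. In Section~\ref{sec:prelim} we state two component results and deduce Theorem~\ref{thm:main}. The components are proved in Sections~\ref{sec:greedy} and~\ref{sec:aug}, and Section~\ref{sec:final} comments on the scope of the proof.

\section{Exposition}\label{sec:expo}

Fix a Latin square of order $n$, where $n$ is large. Let $V_1$, $V_2$ and $V_3$ be its sets of rows, columns and symbols, taken to be disjoint and indexed modulo 3. We call these sets \emph{classes}. Let $H$ be the 3-uniform hypergraph on $V_1\cup V_2\cup V_3$ which has, for each cell, an edge consisting of its row, column and symbol. Transversals are then the matchings in $H$, so we want a matching with $n-1$ edges.

Two vertices $u,v$ from different classes lie in exactly one edge, whose third vertex we denote by $u\circ v$. For fixed $u$, the map $v\mapsto u\circ v$ is a bijection from either of the classes not containing $u$ to the other.

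\subsection{Notation}

We write $[k]=\{1,\ldots,k\}$, and $a\pm b$ stands for a number in $[a-b,a+b]$. The number of edges of a hypergraph $G$ is $e(G)$. For a matching $M$ in $G$, the set of vertices it covers is $V(M)$, and $G-V(M)$ is the subhypergraph induced on the other vertices. A subhypergraph of $H$ is \emph{$(m,D,\eps)$-regular} if it has $m\geq1$ vertices in each class and all of its degrees are $(1\pm\eps)D$. Implicit constants are absolute, and $o(1)$ terms tend to 0 as $n\to\infty$ uniformly in all other parameters. Throughout, we set
\begin{equation}\label{eq:ell}
\rho=\frac{2}{3n}\quad\text{and}\quad \ell=\lceil\log_{4/3}n\rceil,\quad\text{so that}\quad n\leq(4/3)^\ell\leq 2n.
\end{equation}

\subsection{Proof sketch}\label{sec:sketch}

Suppose that a matching $M$ covers $x_0$ but not $y_0$, where these vertices are in the same class, and that we would like it to cover $y_0$ instead. Write the edge of $M$ at $x_0$ as $\{x_0,z_1,y_1\}$, and replace it by the edge $\{y_0,z_1,x_1\}$ through $y_0$ and $z_1$. To repair the matching we must now release $x_1$ from its old edge, and we have $y_1$ to spare. This is the problem we started with, so we can repeat the step. We succeed if some $x_j$ turns out to be a second uncovered vertex, $b$ say.

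At each step there are \emph{two} ways to continue, as either of the other vertices of the edge at $x_{j-1}$ may be taken as $z_j$. If $M$ is random and covers two thirds of the vertices, then the number of possibilities should grow by a factor of $4/3$ at each step. After $\ell$ steps there are about $n$ of them, so there is a good chance that one ends at $b$. In other words, a second uncovered vertex allows the first to be moved to many different places. If two vertices are uncovered in each class, we can therefore hope to move three of the six onto an edge, and add this edge to $M$.

We show that, for every choice of the six vertices, a random greedy matching contains $n^{1-o(1)}$ disjoint structures which do this. The matching extends to one with $n-n^{1-c}$ edges, for a constant $c>0$, and each exchange disturbs only $3\ell$ edges. Thus the structures are not used up before we reach $n-1$ edges.

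\section{Preliminaries}\label{sec:prelim}

\subsection{Ladders and augmenters}

We first name the structures that appeared in the sketch.

\begin{defn}
A \emph{ladder} is a sequence $L=(x_0,y_0;\,z_1,x_1,y_1;\,\ldots;\,z_\ell,x_\ell,y_\ell)$ of vertices, not necessarily distinct, in which each $x_j$ is in the same class as $y_j$ and, for each $j\in[\ell]$,
\[
e_j=\{x_{j-1},z_j,y_j\}\quad\text{and}\quad f_j=\{y_{j-1},z_j,x_j\}
\]
are edges of $H$. We say that $L$ runs \emph{from $y_0$ to $x_\ell$}. These two entries are its \emph{ends}, and the other $3\ell$ entries are \emph{inner}. The \emph{foot} of $L$ is $x_0$, and its \emph{$j$th rung} is $(z_j,x_j,y_j)$. Let $E(L)=\{e_1,\ldots,e_\ell\}$ and $F(L)=\{f_1,\ldots,f_\ell\}$.
\end{defn}

Given $x_{j-1}$ and $y_{j-1}$, the $j$th rung is determined by $z_j$, since
\begin{equation}\label{eq:step}
x_j=y_{j-1}\circ z_j\quad\text{and}\quad y_j=x_{j-1}\circ z_j.
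\end{equation}
The \emph{reverse} of $L$ is defined by $x_j'=y_{\ell-j}$, $y_j'=x_{\ell-j}$ and $z_j'=z_{\ell+1-j}$. It is a ladder from $x_\ell$ to $y_0$ with foot $y_\ell$, and it has the same edges $e_j$ and $f_j$ in the opposite order.

\begin{defn}
A \emph{gap} is a set $Y$ of six vertices, two in each class. We fix a labelling $Y\cap V_i=\{a_i,b_i\}$ for each gap. A \emph{$Y$-augmenter} is a triple $A=(L_1,L_2,L_3)$ of ladders such that $L_i$ runs from $a_i$ to $b_{i+1}$ for each $i$, all $9\ell+6$ entries are distinct, and the three feet form an edge of $H$. Let $V(A)$ be the set of entries, and let $E(A)=\bigcup_iE(L_i)$ and $F(A)=\bigcup_iF(L_i)$.
\end{defn}

Both $E(A)$ and $F(A)$ are matchings with $3\ell$ edges. The first covers exactly $V(A)\setminus Y$, while the second lies in $V(A)$ and misses the feet. This gives the following.
\begin{enumerate}[label=$(\ast)$]
\item If a matching $M$ contains $E(A)$ and covers no vertex of $Y$, then replacing $E(A)$ by $F(A)$ and the edge formed by the feet gives a matching with $|M|+1$ edges.\label{swap}
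\end{enumerate}

\subsection{Main component results}

Let $G$ be $(m,D,\eps)$-regular. Starting with $M_0=\emptyset$, at each step $t=1,\ldots,4m$ sample an edge of $G$ uniformly and independently of all earlier samples. Form $M_t$ by adding this edge to $M_{t-1}$ if it is disjoint from $V(M_{t-1})$, and otherwise let $M_t=M_{t-1}$. We call $M_{4m}$ a \emph{random greedy matching} in $G$. Our first component describes this matching.

\begin{theorem}[Random greedy matchings]\label{thm:greedy}
There is a constant $C\geq1$ for which the following holds for large $n$. Let $G\subset H$ be $(m,D,\eps)$-regular, where $D\geq n^{0.99}$ and $n^{-1/3}\leq\eps\leq n^{-1/4}$, and let $M$ be a random greedy matching in $G$.
\begin{enumerate}[label=\textup{\textbf{A\arabic*}}]
\item If a real function $\phi$ satisfies $|\phi(N)-\phi(N')|\leq|N\triangle N'|$ for all matchings $N,N'$ in $G$, then $\P(|\phi(M)-\E\phi(M)|>n^{0.6})\leq\exp(-n^{0.1})$.\label{A1}
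\item For each matching $S$ in $G$ with $|S|\leq\log^2n$, we have $\P(S\subset M)=(1+o(1))\big(\frac{2}{3D}\big)^{|S|}$.\label{A2}
\item With probability $1-o(1)$, $G-V(M)$ is $(m',D/9,C\eps)$-regular for some $m'\leq m/2$.\label{A3}
\end{enumerate}
\end{theorem}

When $G=H$, the probability in \ref{A2} is $(1+o(1))\rho^{|S|}$. Our second component supplies the first and second moment estimates for augmenters at this density.

\begin{theorem}[Augmenters]\label{thm:aug}
For large $n$ and each gap $Y$, there is a family $\cA$ of $Y$-augmenters with the following properties.
\begin{enumerate}[label=\textup{\textbf{B\arabic*}}]
\item $|\cA|\rho^{3\ell}\geq n^2/100$.\label{B1}
\item For each $A\in\cA$, we have $\sum_{A'}\rho^{|E(A')\setminus E(A)|}\leq n\ell^{60}$, where the sum is over the $A'\in\cA$ for which $E(A)\cap E(A')\neq\emptyset$ and $E(A)\cup E(A')$ is a matching.\label{B2}
\end{enumerate}
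\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main} from the component results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a gap $Y$ and a matching $N$, let $\nu_Y(N)$ be the largest number of $Y$-augmenters $A$ whose sets $E(A)$ are pairwise disjoint subsets of $N$. Note that $|\nu_Y(N)-\nu_Y(N')|\leq|N\triangle N'|$. Let $M$ be a random greedy matching in $H$. As $H$ is $(n,n,n^{-1/3})$-regular, Theorem~\ref{thm:greedy} applies to $M$.

Fix a gap $Y$, take $\cA$ from Theorem~\ref{thm:aug}, and let $\mu=|\cA|\rho^{3\ell}$ and $\theta=1/(4n\ell^{60})$. Select each $A\in\cA$ with $E(A)\subset M$ independently with probability $\theta$. Then discard one member of each selected pair $A\neq A'$ with $E(A)\cap E(A')\neq\emptyset$. For any such pair, $E(A)\cup E(A')$ is a matching, as it lies in $M$. By \ref{A2}, \ref{B2} and \ref{B1}, therefore,
\[
\E\nu_Y(M)\geq(1-o(1))\theta\mu-(1+o(1))\theta^2\mu\cdot n\ell^{60}\geq\frac{\theta\mu}{2}\geq\frac{n}{800\ell^{60}}.
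\]
There are at most $n^6$ gaps. By \ref{A1}, \ref{A3} and a union bound, we can fix an outcome $M$ such that $H-V(M)$ is $(m_1,n/9,Cn^{-1/3})$-regular for some $m_1\leq n/2$, and
\begin{equation}\label{eq:many}
\nu_Y(M)\geq\frac{n}{10^3\ell^{60}}\quad\text{for every gap }Y.
\end{equation}

Now extend $M$ by applying \ref{A3} repeatedly to the hypergraph induced on the uncovered vertices. After $r$ rounds in all, this hypergraph is $(m_r,n/9^r,C^rn^{-1/3})$-regular for some $m_r\leq n/2^r$, so another round is possible as long as $(9C)^r\leq n^{0.01}$. We obtain a matching $M^+\supset M$ with $|M^+|\geq n-n^{1-c}$, for an absolute constant $c>0$.

Finally, let $N$ be a largest matching in $H$ subject to
\begin{equation}\label{eq:close}
|M\setminus N|\leq3\ell\,(|N|-|M^+|),
\end{equation}
a condition which $M^+$ satisfies. Suppose that $|N|\leq n-2$, so that some gap $Y$ is disjoint from $V(N)$. By \eqref{eq:many} and \eqref{eq:close}, we have $|M\setminus N|\leq3\ell n^{1-c}<\nu_Y(M)$. Hence some $Y$-augmenter $A$ has $E(A)\subset N$. Applying \ref{swap} removes $3\ell$ edges from $N$ and gives a matching with $|N|+1$ edges. This matching again satisfies \eqref{eq:close}, a contradiction. Thus, $|N|\geq n-1$.
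\end{proof}

\subsection{Concentration inequality}

We need Azuma's inequality in the following form (see~\cite[Chapter~7]{AS}).

\begin{lemma}\label{lem:azuma}
If $X_0,\ldots,X_T$ is a martingale with $|X_t-X_{t-1}|\leq K$ for all $t\in[T]$, then $\P(|X_T-X_0|>\lambda)\leq2\exp(-\lambda^2/(2K^2T))$ for all $\lambda>0$.
\end{lemma}

\section{Random greedy transversals}\label{sec:greedy}

To prove Theorem~\ref{thm:greedy}, we first establish concentration. This lets us follow the degrees through the process using only their expectations, and the other two properties are then read off from the degrees.

\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
Note that $e(G)=(1\pm\eps)mD$ and, as two vertices lie in at most one edge, $(1-\eps)D\leq m\leq n$. Let $\beta=\exp(-n^{0.1})$.

\medskip
\noindent\textbf{Concentration.}
Fix two sequences of $s$ samples which differ only in the last, and continue both with the same random samples. Call the resulting matchings $M_t$ and $M_t'$, and let $\Phi_t=|M_t\triangle M_t'|$, so that $\Phi_s\leq2$. For $t\geq s$ we have $\Phi_{t+1}\leq\Phi_t+1$, and $\Phi_{t+1}=\Phi_t$ unless the next sample meets an edge of $M_t\triangle M_t'$. Given the past, it does so with probability at most $3\Phi_t(1+\eps)D/e(G)\leq4\Phi_t/m$. Hence $\E\Phi_t\leq2(1+4/m)^{4m}\leq2e^{16}$ for all $t\leq4m$.

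Thus, for $\phi$ as in \ref{A1} and any $t\leq 4m$, revealing one more sample changes the conditional expectation of $\phi(M_t)$ by at most $2e^{16}$. There are at most $4n$ samples, so Lemma~\ref{lem:azuma} gives
\begin{equation}\label{eq:conc}
\P\big(|\phi(M_t)-\E\phi(M_t)|>n^{0.6}\big)\leq\exp(-\Omega(n^{0.2})).
\end{equation}
In particular, \ref{A1} holds.

\medskip
\noindent\textbf{Degrees.}
For each vertex $v$ of $G$, covered or not, let $d_t(v)$ be the number of edges $\{v,u,w\}$ of $G$ with $u,w\notin V(M_t)$. Let
\[
q_t=\frac1{1+2t/m}\quad\text{and}\quad\delta_t=\eps+\max_v\left|\frac{\E d_t(v)}{D}-q_t\right|,
\]
so that $\delta_0\leq2\eps$ and $\delta_t\leq2$ for all $t$. As a function of $M_t$, the quantity $d_t(v)/3$ satisfies the condition in \ref{A1}. Since $3n^{0.6}\leq\eps D$, it follows from \eqref{eq:conc} that, for each $t$, with probability at least $1-\beta$,
\begin{equation}\label{eq:deg}
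d_t(v)=(q_t\pm\delta_t)D\quad\text{for every vertex }v\text{ of }G.
\end{equation}

An edge $\{v,u,w\}$ counted by $d_t(v)$ is not counted by $d_{t+1}(v)$ exactly when the next sample avoids $V(M_t)$ and contains $u$ or $w$. There are $d_t(u)+d_t(w)\pm1$ such samples. So, whenever $M_t$ satisfies \eqref{eq:deg},
\[
\E\big(d_{t+1}(v)-d_t(v)\mid M_t\big)=-\frac{(q_t+O(\delta_t))D\cdot(2q_t+O(\delta_t))D}{(1\pm\eps)mD}=-\frac{2D}{m}\big(q_t^2+O(\delta_t)\big).
\]
As $|d_{t+1}(v)-d_t(v)|\leq3$ and $\beta=o(\eps/m)$, the same estimate holds for $\E d_{t+1}(v)-\E d_t(v)$. Comparing it with $q_{t+1}-q_t=-2q_t^2/m+O(1/m^2)$ gives $\delta_{t+1}\leq(1+O(1/m))\delta_t$. Therefore, $\delta_t=O(\eps)$ for all $t\leq4m$.

\medskip
\noindent\textbf{Small matchings.}
Let $S=\{g_1,\ldots,g_s\}$ be a matching in $G$ with $s\leq\log^2n$, and fix distinct times $\tau_1,\ldots,\tau_s\in[4m]$. Let $B_t$ be the event that each $g_i$ with $\tau_i\leq t$ was added at step $\tau_i$, and each $g_i$ with $\tau_i>t$ avoids $V(M_t)$. Let $s_t$ be the number of $i$ with $\tau_i>t$. Note that $\P(B_0)=1$ and $B_{t+1}\subset B_t$.

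If $t+1=\tau_i$ for some $i$, then $\P(B_{t+1})=\P(B_t)/e(G)$. Otherwise, given $B_t$, the event $B_{t+1}$ fails exactly when the next sample avoids $V(M_t)$ and contains one of the $3s_t$ vertices of the edges $g_i$ with $\tau_i>t$. Only $O(s^2)$ edges contain more than one of these vertices, so, if \eqref{eq:deg} holds, there are $3s_tq_tD+O(s\eps D)$ such samples. Hence, for these $t$,
\[
\P(B_{t+1})=\P(B_t)\exp\Big(-\frac{3s_tq_t}{m}+O\Big(\frac{s\eps}{m}\Big)\Big)+O(\beta).
\]
Furthermore,
\[
\sum_{t=0}^{4m-1}\frac{3s_tq_t}{m}=\sum_{i=1}^s\sum_{t=0}^{\tau_i-1}\frac{3q_t}{m}=-\frac32\sum_{i=1}^s\ln q_{\tau_i}+O\Big(\frac sm\Big),
\]
and the $s$ terms with $t+1\in\{\tau_1,\ldots,\tau_s\}$ contribute $O(s^2/m)$ to the left-hand side. As $s\eps$ and $s^2/m$ are both $o(1)$, we get
\[
\P(B_{4m})=(1+o(1))\prod_{i=1}^s\frac{q_{\tau_i}^{3/2}}{mD}+O(m\beta).
\]
The product is at least $\exp(-O(\log^3n))$, so the term $O(m\beta)$ can be dropped.

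Summing over all choices of distinct $\tau_1,\ldots,\tau_s$ gives $\P(S\subset M)$. As $1/9\leq q_t\leq1$, allowing repeated times changes the sum of the products by a factor of only $1+O(s^2/m)$. Now \ref{A2} follows, because
\[
\frac1m\sum_{t=1}^{4m}q_t^{3/2}=\int_0^4(1+2x)^{-3/2}\,dx+O\Big(\frac1m\Big)=\frac23+O\Big(\frac1m\Big).
\]

\medskip
\noindent\textbf{The uncovered vertices.}
By \ref{A2} for single edges, $\E|M|=(2/3+o(1))m$. So, by \ref{A1}, with probability $1-o(1)$ each class of $G$ has $m-|M|=(1/3+o(1))m$ uncovered vertices. The degree of such a vertex $v$ in $G-V(M)$ is $d_{4m}(v)$. As $q_{4m}=1/9$ and $\delta_{4m}=O(\eps)$, \ref{A3} follows from \eqref{eq:deg} if $C$ is a large enough constant.
\end{proof}

\section{Augmenting structure}\label{sec:aug}

It remains to prove Theorem~\ref{thm:aug}, so fix a gap $Y$. In order to control how augmenters overlap, we use only those which span essentially no edges but their own.

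\begin{defn}\label{defn:clean}
A $Y$-augmenter $A$ is \emph{clean} if there is a set $Z$ of at most 15 vertices such that every edge of $H$ contained in $V(A)\setminus Z$ belongs to $E(A)\cup F(A)$.
\end{defn}

Let $\cA$ be the family of all clean $Y$-augmenters. We check \ref{B1} in Section~\ref{sec:count} and \ref{B2} in Section~\ref{sec:overlap}.

\subsection{Proof of Theorem~\ref{thm:aug}: clean augmenters are plentiful}\label{sec:count}

The \emph{type} of a ladder is the sequence $(t_0,\ldots,t_\ell)$ in $\mathbb{Z}_3$ for which $x_j,y_j\in V_{t_j}$. Consecutive terms differ, and $z_j$ lies in the class other than $V_{t_{j-1}}$ and $V_{t_j}$. For each $i$, at least $2^{\ell-2}$ sequences have $t_0=i$, $t_\ell=i+1$ and no two consecutive terms equal, as any choice of $t_1,\ldots,t_{\ell-2}$ leaves a choice for $t_{\ell-1}$.

For each such sequence, the ladders of that type from $a_i$ to $b_{i+1}$ correspond exactly to the $n^\ell$ choices of $x_0,z_1,\ldots,z_{\ell-1}$ from their classes. Indeed, \eqref{eq:step} determines the first $\ell-1$ rungs, and then the ladder ends at $b_{i+1}$ if and only if $z_\ell=y_{\ell-1}\circ b_{i+1}$.

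\begin{claim}\label{clm:uniform}
In a uniformly random ladder of a given type from $a_i$ to $b_{i+1}$, each inner entry is uniform on its class, and any two inner entries are equal with probability at most $1/n$.
\end{claim}
\begin{claimproof}{\ref{clm:uniform}}
The foot $x_0$ is uniform. By \eqref{eq:step}, for $j\in[\ell-1]$, each of $z_j$, $x_j$ and $y_j$ is uniform given $x_0$ and the earlier rungs. Within a rung only $x_j$ and $y_j$ share a class, and by \eqref{eq:step} they are equal only if $x_0=y_0$, which has probability $1/n$. This proves the claim for the inner entries other than $z_\ell$ and $y_\ell$. The same argument for the reverse ladder proves it for the inner entries other than $z_1$ and $x_0$.

This leaves the four pairs with one entry from $\{x_0,z_1\}$ and one from $\{z_\ell,y_\ell\}$. Given $x_0$ and $z_1$, the entry $y_{\ell-1}$ is uniform, and hence so is $z_\ell=y_{\ell-1}\circ b_{i+1}$. By reversal, $z_1$ is uniform given $y_\ell$. Lastly, $x_0\in V_i$ and $y_\ell\in V_{i+1}$ are never equal.
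\end{claimproof}

Fix a type for each $i\in[3]$. Choose a uniformly random edge of $H$ to give the three feet, and choose $z_1,\ldots,z_{\ell-1}$ for each ladder uniformly and independently. This produces each of $n^{2}\cdot n^{3(\ell-1)}=n^{3\ell-1}$ triples $A=(L_1,L_2,L_3)$ with equal probability. Any two of the feet are uniform and independent, and thus so are any two of the ladders. By Claim~\ref{clm:uniform} and a union bound, all the entries are distinct, and so $A$ is a $Y$-augmenter, with probability $1-O(\ell^2/n)$.

Let $Z$ consist of $Y$, the three feet, and the entries $z_\ell$ and $y_\ell$ of each ladder, so that $|Z|\leq15$. The other entries make up the first $\ell-1$ rungs of each ladder. Reveal the feet, and then reveal these rungs one at a time, going along each ladder in order. Each entry of a rung is uniform given everything revealed before that rung. So, with probability $1-O(\ell^3/n)$, no entry of any of these rungs equals $u\circ v$ for two entries $u,v$ of earlier rungs.

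When both events hold, an edge inside $V(A)\setminus Z$ must have two vertices in the last rung that it meets. These are $\{z_j,y_j\}$ or $\{z_j,x_j\}$, so it is the edge $e_j$ or $f_j$ of that ladder. Thus, $A\in\cA$ with probability $1-o(1)$. Summing over the types and using \eqref{eq:ell},
\[
|\cA|\rho^{3\ell}\geq(1-o(1))\,2^{3(\ell-2)}n^{3\ell-1}\Big(\frac{2}{3n}\Big)^{3\ell}=(1-o(1))\frac{(4/3)^{3\ell}}{64n}\geq\frac{n^2}{100},
\]
which is \ref{B1}.

\subsection{Proof of Theorem~\ref{thm:aug}: overlapping augmenters}\label{sec:overlap}

Fix $A\in\cA$, let $W=V(A)$, and take $Z$ as in Definition~\ref{defn:clean}. Call a ladder $L$ \emph{compatible} if its entries are distinct, its ends are in $Y$, its inner entries are not in $Y$, and $E(L)\cup E(A)$ is a matching. Give it the \emph{weight} $\rho^{|E(L)\setminus E(A)|}$. Reversal preserves both compatibility and weight.

The \emph{pattern} of a compatible ladder is the pair $(I,J)$, where
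\[
I=\{0\leq j\leq\ell:x_j\in W\}\quad\text{and}\quad J=\{j\in[\ell]:f_j\cap Z\neq\emptyset\}.
\]
We have $\ell\in I$ as $x_\ell\in Y$, and $|J|\leq15$ as the edges $f_j$ are disjoint. Since $E(A)$ covers exactly $W\setminus Y$, compatibility gives, for each $j\in[\ell]$,
\begin{equation}\label{eq:inside}
e_j\in E(A)\iff j-1\in I.
\end{equation}
Call $j\in[\ell]$ an \emph{arrival} if $j-1\notin I$ and $j\in I$. We show that each arrival costs a factor of almost $n$, while a ladder has almost no freedom as long as it stays in $W$.

\begin{claim}\label{clm:weight}
The compatible ladders with any given foot have total weight $O(\ell^{18})$. Those among them with at least two arrivals have total weight $O(\ell^{21}/n)$.
\end{claim}
\begin{claimproof}{\ref{clm:weight}}
Fix the foot $x_0$, one of the two possible ends $y_0$, and a pattern $(I,J)$ with $k$ arrivals. Choose $z_1,\ldots,z_\ell$ in turn. By \eqref{eq:inside}, step $j$ contributes a factor of $\rho$ to the weight if $j-1\notin I$, and a factor of 1 otherwise. Whatever the earlier choices were, this factor multiplied by the number of choices for $z_j$ is bounded as follows.
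\begin{enumerate}[label=\roman*)]
\item If $j-1\notin I$ and $j\notin I$, it is at most $2n\rho=4/3$.\label{c1}
\item If $j$ is an arrival, it is at most $|W|\rho$, as $z_j=y_{j-1}\circ x_j$ and $x_j\in W$.\label{c2}
\item If $j-1\in I$, it is at most 2, as $z_j$ is one of the other two vertices in the edge of $E(A)$ containing $x_{j-1}$.\label{c3}
\item If $j-2,j-1,j\in I$ and $j\notin J$, it is at most 1.\label{c4}
\end{enumerate}
To see \ref{c4}, note that here $e_{j-1},e_j\in E(A)$, so $f_j=\{y_{j-1},z_j,x_j\}$ lies in $W\setminus Z$. It meets $e_j$ and differs from it, so it is not in $E(A)$. As $A$ is clean, $f_j$ must be the unique edge of $F(A)$ containing $y_{j-1}$. Thus $e_j$ and $f_j$ are both determined by the earlier choices, and so is their common vertex $z_j$.

The set $I$ is a union of at most $k+1$ intervals, so at most $2(k+1)+15$ steps fall under \ref{c3} but not \ref{c4}. The steps under \ref{c1} contribute at most $(4/3)^\ell\leq2n$ together, and there are none if $k=0$, since $\ell\in I$. The set $I$ is determined by the at most $2k$ places where membership of it changes, so there are at most $(\ell+1)^{2k+15}$ patterns with $k$ arrivals.

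Let $\eta=4(\ell+1)^2|W|\rho=O(\ell^3/n)$. We have shown that the compatible ladders with foot $x_0$ and $k$ arrivals have total weight $O(\ell^{15})$ if $k=0$, and $O(\ell^{15}n\eta^k)$ if $k\geq1$. Summing over $k\geq0$, and over $k\geq2$, gives the claim.
\end{claimproof}

Now consider the compatible ladders $L$ with $E(L)\cap E(A)\neq\emptyset$. Those with $e_1\in E(A)$ have their foot in $W$, so by Claim~\ref{clm:weight} their total weight is $O(\ell^{19})$. By reversal, the same is true of those with $e_\ell\in E(A)$. For any other, \eqref{eq:inside} shows that $I$ contains neither $0$ nor $\ell-1$ but contains some index between them. As $\ell\in I$, such a ladder has at least two arrivals. Summing over the $3n$ possible feet, these ladders have total weight $O(\ell^{21})$. Altogether, the compatible ladders with $E(L)\cap E(A)\neq\emptyset$ have total weight $O(\ell^{21})$.

Each $A'$ in the sum in \ref{B2} consists of three compatible ladders, and its term in the sum is the product of their weights. One of them has $E(L)\cap E(A)\neq\emptyset$. Once this ladder and a second are chosen, the foot of the third is determined, because the feet form an edge. By Claim~\ref{clm:weight}, the sum is therefore at most
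\[
3\cdot O(\ell^{21})\cdot O(n\ell^{18})\cdot O(\ell^{18})\leq n\ell^{60}.
\]
This is \ref{B2}, and completes the proof of Theorem~\ref{thm:aug}.\qed

\section{Final remarks}\label{sec:final}

\noindent\textbf{Why the proof stops at $n-1$.}
Suppose that the classes are copies of an abelian group and the edges are the triples with sum 0. By \eqref{eq:step}, the difference $d=x_j-y_j$ is constant along a ladder. Exchanging $E(L)$ for $F(L)$ in a ladder from $a$ to $b$ therefore turns the uncovered vertices $a$ and $b$ into $a+d$ and $b-d$. The sum of the uncovered vertices is preserved, as it must be, and the vertex $b-d$ takes whatever value this requires. We never prescribe where this vertex lands, which is why we do not need to identify any algebraic structure in the square. With only one uncovered vertex in each class, no vertex is left to play this role. In particular, the argument says nothing about full transversals when $n$ is odd.

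\medskip

\noindent\textbf{Related results.}
Montgomery~\cite{Mont} also proves versions of Theorem~\ref{thm:main} for Latin arrays, Steiner triple systems and certain pseudorandom coloured graphs. We have not reproved these here. It would be interesting to know whether ladders also give a short proof of the pseudorandom version, which is the one needed in~\cite{BMMP}.

\end{document}
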